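\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[DNLS with bounded initial data]{Global well-posedness for the derivative Schr\"odinger equation with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derivative nonlinear Schr\"odinger equation on the line has a unique global solution for every initial datum in the H\"older space $C^s$, $s>3/2$. No decay, periodicity, smallness or spectral condition is assumed. In particular, the result covers all smooth quasi-periodic data and infinite sums of traveling waves. For smooth data the amplitude of the solution is $O(|t|^{1+\epsilon})$ for every $\epsilon>0$. The exponent $1$ is optimal: we construct a smooth bounded datum whose solution has amplitude at least of order $t/\log t$ along a sequence of times.
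\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{DNLS}
\left\{\begin{aligned}
&i\partial_tu+\partial_x^2u+i\partial_x(|u|^2u)=0,\qquad (t,x)\in\R^2,\\
&u(0,x)=u_0(x),
\end{aligned}\right.
\end{equation}
with data which are bounded but need not decay. The equation models Alfv\'en waves in a magnetized plasma \cite{MOMT}, and it is completely integrable \cite{KN}. It is invariant under $u\mapsto\overline{u(-t,-x)}$ and under the scaling $u\mapsto\mu^{1/2}u(\mu^2t,\mu x)$. Decaying solutions conserve the mass, momentum and energy
\[
\int|u|^2,\qquad \int\Im(\bar uu_x)+\tfrac12|u|^4,\qquad
\int|u_x|^2+\tfrac32|u|^2\Im(\bar uu_x)+\tfrac12|u|^6 .
\]
The scaling preserves the mass, and these three quantities fail to control the $H^1$ norm once the mass reaches $4\pi$.

For this reason the global theory was long restricted to mass below $2\pi$ \cite{HO}, and later below $4\pi$ \cite{Wu}. Large data were treated by Jenkins, Liu, Perry and Sulem \cite{JLPS} in a weighted space, by Bahouri and Perelman \cite{BP} in $H^{1/2}$, and by Harrop-Griffiths, Killip, Ntekoume and Vi\c{s}an \cite{HKNV} in $L^2$.

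\begin{theorem}[\cite{BP,HKNV}]\label{thm:known}
Equation \eqref{DNLS} is globally well-posed in $H^k(\R)$ for every $k\ge0$. In particular, data in $C_c^\infty(\R)$ generate global smooth solutions, all of whose derivatives are bounded on each strip $|t|\le T$.
\end{theorem}

Two lines of research lead beyond this theorem. The first concerns traveling waves. Orbital stability was proved for one exponentially decaying wave by Colin and Ohta \cite{CO}, for sums of two waves by Miao, Tang and Xu \cite{MTX}, for finite sums by Le Coz and Wu \cite{LW}, and for the algebraic wave by Shen, Wu and Yang \cite{SWY}. The results on sums assume conditions on the speeds. An infinite sum of waves of comparable size has infinite mass, and Theorem \ref{thm:known} does not even provide its evolution.

The second concerns non-decaying backgrounds. The periodic problem was studied by Herr \cite{Herr}, and recently by Bahouri and Perelman \cite{BP2}. There are local results in Zhidkov spaces \cite{Tin} and for quasi-periodic data with rapidly decaying Fourier coefficients \cite{DLX}. The Cauchy problem for general bounded or almost periodic data is a well-known question for integrable equations; see Deift \cite{Deift} and Kotani \cite{Kot} for KdV, and Dodson, Soffer and Spencer \cite{DSS} for the cubic NLS. We know of no existence result for DNLS with general bounded data, even locally in time. The conserved quantities are then infinite, and their densities are not coercive. Moreover, the linear flow loses derivatives on bounded functions, which obstructs a direct iteration.

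For non-integer $s>0$, let $C^s$ be the space of functions on $\R$ which are bounded together with their derivatives up to order $\lfloor s\rfloor$, the last one being uniformly H\"older continuous with exponent $s-\lfloor s\rfloor$. All H\"older exponents below are non-integer. Put $C_b^\infty=\bigcap_sC^s$ and $\langle t\rangle=1+|t|$. A \emph{solution} on an interval $I\ni0$ is a continuous function on $I\times\R$ which satisfies \eqref{DNLS} in the sense of distributions. It is \emph{admissible} if, for some $\alpha>1/2$, the norm $\|u(t)\|_{C^\alpha}$ is bounded on compact subsets of $I$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $s>3/2$ and $\|u_0\|_{C^s}\le M$, with $M$ arbitrary.
\begin{enumerate}
\item Equation \eqref{DNLS} has a global admissible solution $u$. Every admissible solution with datum $u_0$ coincides with $u$ on its interval of definition.
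\item Let $\kappa=1+\frac{10}{2s-3}$ and $0<\alpha<s-1$. Then, for all $t\in\R$,
\[
\|u(t)\|_{L^\infty}\le C(s,M)\langle t\rangle^{\kappa},\qquad
\|u(t)\|_{C^\alpha}\le C(s,\alpha,M)\langle t\rangle^{(2\alpha+1)\kappa}.
\]
\item Let $f_n,g_n$ be bounded sequences in $C^s$. If $f_n-g_n\to0$ locally uniformly, the difference of the corresponding solutions tends to zero locally uniformly on $\R^2$. If $f_n-g_n\to0$ uniformly, it tends to zero uniformly on each strip $|t|\le T$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ap}
Let $s>3/2$. If $u_0\in C^s$ is almost periodic in the sense of Bohr, then so is $u(t)$ for every $t$, and its frequency module is contained in that of $u_0$. If $u_0(x)=U_0(\omega x)$ with $U_0\in C^s(\mathbb T^d)$ and $\omega\in\R^d$, then $u(t,x)=U(t,\omega x)$ for some $U\in C(\R\times\mathbb T^d)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item No Diophantine condition is imposed on $\omega$. For decaying or periodic data, the constants in Theorem \ref{thm:main} do not depend on the mass or on the period.
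\item The theorem applies to infinite sums of exponentially decaying traveling waves with uniformly separated centers and parameters in a compact set. The speeds may be ordered in any way, so collisions are allowed.
\item The loss of one derivative is already present in the linear equation. A packet $\chi(x/N)e^{-ix^2/4}$ has amplitude $1$ and frequencies $O(N)$, and it focuses to amplitude of order $N$ at $t=1$. We do not claim that the threshold $3/2$ is optimal.
\end{enumerate}
\end{remark}

Our second result determines how fast the amplitude can grow.

\begin{theorem}\label{thm:growth}
If $u_0\in C_b^\infty$, then $\|u(t)\|_{L^\infty}\le C(u_0,\epsilon)\langle t\rangle^{1+\epsilon}$ for every $\epsilon>0$. On the other hand, there exists $u_0\in C_b^\infty$ whose solution satisfies
\[
\limsup_{t\to+\infty}\ \frac{\log t}{t}\,\|u(t)\|_{L^\infty}\ \ge\ \frac12 .
\]
\end{theorem}

\begin{remark}
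The proofs use the Lax pair, but no scattering data and no conservation laws. Several ingredients have precedents.
\begin{enumerate}
\item The factorization of a matrix loop on a large circle goes back to Segal and Wilson \cite{SW} and Zhou \cite{Zhou}. It was used for DNLS with decaying data in \cite{JLPS}. Kotani \cite{Kot} constructed KdV flows from Weyl functions on an unbounded contour around the spectrum.
\item The use of a non-analytic extension and a $\bar\partial$ equation is due to McLaughlin and Miller \cite{MM}. Our uniqueness argument is modeled on Bennewitz's proof \cite{Ben} of the local Borg--Marchenko theorem.
\item The central step here is a quantitative bound for the factorization, obtained by comparing two subharmonic functions (Step 3 of Section \ref{sect:exist}). It uses only that the transfer matrix is unitary on the real axis, and it needs no information on the spectrum inside the circle.
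\end{enumerate}
\end{remark}

In Section \ref{sect:weyl} we construct and estimate the Weyl function of a bounded potential. In Section \ref{sect:uniq} we describe its time evolution and prove uniqueness. Section \ref{sect:exist} contains the a priori estimate and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:ap}. Theorem \ref{thm:growth} is proved in Section \ref{sect:growth}. Appendix \ref{app:flow} constructs the transfer matrix of a rough solution, and Appendix \ref{app:sol} verifies the multi-soliton formulas.

\section{Properties of the Weyl function}\label{sect:weyl}

The spectral parameter is $\zeta\in\C$, and we always write $\lambda=\zeta^2$. We put $F^\sharp(\zeta)=\overline{F(\bar\zeta)}$ and $\sigma_3=\operatorname{diag}(1,-1)$, and we use the operator norm for matrices. A \emph{ray} is a half-line from the origin of the $\zeta$-plane which is not contained in $\R\cup i\R$. On a ray, $|\Im\lambda|$ is comparable to $|\lambda|$.

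\subsection{The Lax pair and the Riccati equation}
The Kaup--Newell pair \cite{KN} is
\begin{equation}\label{lax}
\begin{gathered}
L=-i\lambda\sigma_3+\zeta Q,\qquad Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\\
P=2\lambda L+i\lambda|u|^2\sigma_3+\zeta\bigl(i\sigma_3Q_x-|u|^2Q\bigr).
\end{gathered}
\end{equation}
Both matrices are traceless, vanish at $\zeta=0$, and are skew-Hermitian for real $\zeta$. For any smooth $u$,
\begin{equation}\label{curv}
L_t-P_x+[L,P]=\zeta\begin{pmatrix}0&r\\-\bar r&0\end{pmatrix},\qquad r=u_t-iu_{xx}+(|u|^2u)_x .
\end{equation}
If $\psi_x=L\psi$, then $(\psi_2^\sharp,-\psi_1^\sharp)^T$ solves the same system, and $m=\psi_1/\psi_2$ satisfies
\begin{equation}\label{ric}
m_x=-2i\lambda m+\zeta u+\zeta\bar um^2 .
\end{equation}
The formal solution of \eqref{ric} is $\sum_{n\ge0}c_n[u]\zeta^{-2n-1}$, where
\begin{equation}\label{rec}
2ic_0=u,\qquad 2ic_{n+1}=-\partial_xc_n+\bar u\sum_{a+b=n}c_ac_b .
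\end{equation}
Thus $c_n[u]$ is a nonzero multiple of $\partial_x^nu$ plus a polynomial in the lower derivatives of $u$ and $\bar u$. It is homogeneous of weight $2n+1$ if $\partial_x^ju$ and $\partial_x^j\bar u$ have weight $2j+1$. By induction, for any $\Lambda>0$,
\begin{equation}\label{equiv}
|c_n[u](x)|\lesssim\Lambda^{2n+1}\quad(n\le j)\qquad\Longrightarrow\qquad|\partial_x^nu(x)|\lesssim\Lambda^{2n+1}\quad(n\le j).
\end{equation}

\subsection{The Weyl function near the real and imaginary axes}

\begin{proposition}\label{prop:weyl}
Let $s>1/2$, $k=\lfloor s\rfloor$ and $\|f\|_{C^s}\le M$. Take $u=f$ in $L$ and in \eqref{ric}, and put $m^0=\sum_{n=0}^kc_n[f]\zeta^{-2n-1}$. There is $C_1=C_1(s,M)$ such that, for $\zeta$ in
\[
\Omega=\bigl\{|\lambda|>C_1,\ |\Im\lambda|>C_1|\lambda|^{1/2-s}\bigr\},
\]
equation \eqref{ric} has a solution $m(x,\zeta)$ on $\R$ which is holomorphic in $\zeta$ and has the following properties. The implicit constants depend only on $s$ and $M$.
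\begin{enumerate}
\item Up to a constant factor, exactly one nonzero solution of $\psi_x=L\psi$ tends to zero as $x\operatorname{sgn}(\Im\lambda)\to+\infty$. At each $x$ it is proportional to $(m,1)^T$. The same holds at the opposite end with $(1,-m^\sharp)^T$.
\item $|m-m^0|\lesssim|\lambda|^{1/2-s}/|\Im\lambda|$.
\item Let $T\ge1$, $N\ge C_1$ and $\frac1{3TN}\le|\eta|\le\frac2{TN}$. Suppose that the points $\zeta=\sqrt{\xi+i\eta}$, $N\le|\xi|\le2N$, lie in $\Omega$. Then, for either choice of the root,
\[
\Bigl(\int_{N\le|\xi|\le2N}|m-m^0|^2(x,\sqrt{\xi+i\eta})\,d\xi\Bigr)^{1/2}\lesssim TN^{1-s}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large $N$ and consider $N/2\le|\lambda|\le4N$. Let $f_N$ be the smooth frequency cutoff of $f$ at scale $N$. Then
\[
\|\partial_x^j(f-f_N)\|_{L^\infty}\lesssim N^{j-s}\quad(j\le k),\qquad\|\partial_x^{k+1}f_N\|_{L^\infty}\lesssim N^{k+1-s}.
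\]
Put
\[
\mu=\sum_{n=0}^kc_n[f_N]\zeta^{-2n-1},\qquad E=-2i\lambda\mu+\zeta f+\zeta\bar f\mu^2-\mu_x .
\]
By \eqref{rec} and the bounds above,
\begin{equation}\label{mu}
|\mu|\lesssim N^{-1/2},\qquad|\mu-m^0|\lesssim N^{-1/2-s},\qquad|E|\lesssim N^{1/2-s}.
\end{equation}

We change variables by $\psi=U\varphi$, where $U=\left(\begin{smallmatrix}1&\mu\\-\mu^\sharp&1\end{smallmatrix}\right)$. A direct computation gives
\[
\varphi_x=\bigl(\operatorname{diag}(a_1,a_2)+B\bigr)\varphi,\qquad B=U^{-1}\begin{pmatrix}0&E\\-E^\sharp&0\end{pmatrix},
\]
with $a_1=-i\lambda-\zeta f\mu^\sharp$ and $a_2=i\lambda-\zeta\bar f\mu$. We have $\|B\|\lesssim N^{1/2-s}$ and
\[
a_1-a_2=-2i(\lambda+h),\qquad h=-\sum_{n=0}^k\Im\bigl(\bar f\,c_n[f_N]\bigr)\lambda^{-n}.
\]
The coefficients of $h$ are real and bounded, so
\begin{equation}\label{imh}
|\Im h|\lesssim N^{-2}|\Im\lambda| .
\end{equation}

Suppose that $\eta=\Im\lambda>0$. The case $\eta<0$ is the same, with integration from $-\infty$. The quotient $\nu=\varphi_1/\varphi_2$ is obtained from
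\begin{equation}\label{nu}
\nu(x)=-\int_x^\infty e^{2i\int_x^y(\lambda+h)}\bigl(B_{12}+(B_{11}-B_{22})\nu-B_{21}\nu^2\bigr)(y)\,dy .
\end{equation}
By \eqref{imh}, the exponential has modulus at most $e^{-\eta(y-x)}$. If $C_1$ is large, \eqref{nu} is a contraction on the unit ball of $L^\infty$. Its solution is holomorphic in $\zeta$ and satisfies $|\nu|\lesssim N^{1/2-s}/\eta$. We set
\[
m=\frac{\mu+\nu}{1-\mu^\sharp\nu},\qquad\text{so that}\quad|m-\mu|\lesssim|\nu| .
\]
Together with \eqref{mu}, this proves (2).

Since $L$ is traceless, $a_1+a_2+\operatorname{tr}B=-\partial_x\log\det U$. Hence
\[
\partial_x\log\varphi_2=i(\lambda+h)-\tfrac12\partial_x\log\det U+O(N^{1/2-s}),
\]
and $\psi$ decays exponentially as $x\to+\infty$. Two solutions which tend to zero at the same end have zero Wronskian. This proves the first part of (1), and the second part follows from the symmetry $\psi\mapsto(\psi_2^\sharp,-\psi_1^\sharp)^T$. In particular, $m$ does not depend on the choice of $N$ or $s$.

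It remains to prove (3). Let $\nu_0$ be the contribution of $B_{12}$ to \eqref{nu}. Cover the two segments by $O(T)$ intervals of radius $\rho=cN/T$, with $c$ small, and let $\lambda_0$ be the center of one of them. By \eqref{imh}, we have $|\Im h|\le\eta/2$ on the disc $|\lambda-\lambda_0|\le2\rho$. Cauchy's estimates on this disc give
\[
e^{2i\int_x^yh}B_{12}(y,\zeta)=\sum_{j\ge0}b_j(y)\Bigl(\frac{\lambda-\lambda_0}{2\rho}\Bigr)^j,\qquad|b_j(y)|\lesssim N^{1/2-s}e^{\eta(y-x)} .
\]
The remaining factor in the integrand is $e^{2i\xi(y-x)}e^{-2\eta(y-x)}$. We apply Plancherel's theorem to each term and sum the geometric series. The $L^2_\xi$ norm of $\nu_0$ on the interval is then $O(N^{1/2-s}\eta^{-1/2})$. Summing the squares over the intervals gives
\[
\sup_x\|\nu_0(x)\|_{L^2_\xi}\lesssim T^{1/2}N^{1/2-s}\eta^{-1/2}\lesssim TN^{1-s}.
\]
By Minkowski's inequality, the other terms in \eqref{nu} contribute at most
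\[
CN^{1/2-s}\eta^{-1}\sup_x\|\nu(x)\|_{L^2_\xi},
\]
which is absorbed on the left when $C_1$ is large. Now (3) follows from \eqref{mu}.
\end{proof}

We call $m$ the Weyl function of $f$, and we write
\[
\Phi[f](\zeta)=\begin{pmatrix}1&m(0,\zeta)\\-m^\sharp(0,\zeta)&1\end{pmatrix}.
\]
On every ray, Proposition \ref{prop:weyl}(2) gives
\begin{equation}\label{ray}
m=m^0+O(|\zeta|^{-2s-1}).
\end{equation}
In particular, $2i\zeta m(x,\zeta)\to f(x)$ and $\Phi[f]\to\Id$ along the ray.

\section{Evolution of the Weyl function and uniqueness}\label{sect:uniq}

If $u$ is a smooth solution, \eqref{curv} provides a matrix $\Psi(t,x,\zeta)$ with
\begin{equation}\label{Psi}
\Psi_x=L\Psi,\qquad\Psi_t=P\Psi,\qquad\Psi(0,0,\zeta)=\Id .
\end{equation}
The next lemma lists the properties of $\Psi(t,0,\zeta)$ that we need, and extends them to admissible solutions.

\begin{lemma}\label{lem:flow}
Let $u$ be an admissible solution on a compact interval $I\ni0$. For each $t\in I$ there is an entire function $\Psi^t:\C\to SL(2,\C)$ with the following properties.
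\begin{enumerate}
\item $\Psi^t(0)=\Id$, the matrix $\Psi^t(\zeta)$ is unitary for real $\zeta$, and $\|\Psi^t(\zeta)\|\le Ce^{C|\zeta|^4}$.
\item On every ray, for large $|\zeta|$,
\begin{equation}\label{flow}
\Psi^t\,\Phi[u(0)]\,e^{2i\lambda^2t\sigma_3}=\Phi[u(t)]\,D,
\end{equation}
where $D(\zeta)$ is diagonal, and $D$ and $D^{-1}$ are bounded on the ray.
\end{enumerate}
The constants may depend on $u$, $I$ and the ray. If $u$ is smooth, then $\Psi^t=\Psi(t,0,\cdot)$.
\end{lemma}

The proof is given in Appendix \ref{app:flow}. We combine it with the following standard fact.

\begin{lemma}\label{lem:PL}
Let $F$ be holomorphic near infinity, with $\|F(\zeta)\|\le Ce^{C|\zeta|^4}$. If $F$ is bounded on every ray for large $|\zeta|$, then $F$ is bounded near infinity.
\end{lemma}

\begin{proof}
Choose finitely many rays which divide the plane into sectors of opening less than $\pi/4$. Apply the Phragm\'en--Lindel\"of principle in each sector.
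\end{proof}

\begin{proposition}\label{prop:uniq}
Two admissible solutions $u,\tilde u$ on $I$ with the same datum are equal.
\end{proposition}

\begin{proof}
Fix $t\in I$. The function $F=\tilde\Psi^t(\Psi^t)^{-1}$ is entire and has the growth allowed in Lemma \ref{lem:PL}. Since the data agree, \eqref{flow} shows that on every ray, for large $|\zeta|$,
\[
F=\Phi[\tilde u(t)]\,\tilde DD^{-1}\,\Phi[u(t)]^{-1}.
\]
This is bounded. By Lemma \ref{lem:PL} and Liouville's theorem, $F\equiv F(0)=\Id$. Both matrices $\Phi$ have unit diagonal, so $\Phi[\tilde u(t)]=\Phi[u(t)]$. Then \eqref{ray} gives $\tilde u(t,0)=u(t,0)$. The same argument applies to the spatial translates of the two solutions.
\end{proof}

\section{Global existence}\label{sect:exist}

Theorem \ref{thm:main} rests on the following estimate, whose constants do not involve the mass.

\begin{proposition}\label{prop:apriori}
Let $s>3/2$ and $0<\alpha<s-1$. Let $u$ be a smooth solution with $u(0)\in C_c^\infty$, as in Theorem \ref{thm:known}, and suppose that $\|u(0)\|_{C^s}\le M$. Then, for $T\ge1$ and $|t|\le T$,
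\[
\|u(t)\|_{L^\infty}\le C(s,M)T^{\kappa},\qquad\|u(t)\|_{C^\alpha}\le C(s,\alpha,M)T^{(2\alpha+1)\kappa}.
\]
\end{proposition}

\begin{proof}
In this proof, implicit constants depend only on $s$, $\alpha$ and $M$. Put
\[
\theta=2\lambda^2t,\qquad K=C_2T^{\frac2{2s-3}},\qquad\Lambda=TK^5=C_2^5T^\kappa,
\]
where $C_2=C_2(s,M)$ is large. Note that
\begin{equation}\label{K}
TK^{3-2s}=C_2^{3-2s}T^{-1}.
\end{equation}
In Steps 1--3, $m$ and $m^0$ denote the functions of Proposition \ref{prop:weyl} for $f=u(0)$, evaluated at $x=0$.

\step{Step 1: Extension of the Weyl function across the axes.}
Let $\chi_0$ be a smooth even function with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For $|\zeta|>K$ define
\[
\chi=\chi_0(T|\lambda|\Im\lambda),\qquad\widehat m=m^0+\chi\,(m-m^0),\qquad
\widehat\Phi=\begin{pmatrix}1&\widehat m\\-\widehat m^\sharp&1\end{pmatrix}.
\]
By \eqref{K}, the support of $\chi$ in $|\zeta|>K$ lies in $\Omega$. On that support,
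\begin{equation}\label{sup}
|m-m^0|\lesssim T|\lambda|^{3/2-s}.
\end{equation}
Hence $\|\widehat\Phi^{\pm1}\|\le2$ if $C_2$ is large. The matrix
\[
Y=\Psi^t\,\widehat\Phi\,e^{i\theta\sigma_3}
\]
satisfies, on $|\zeta|>K$,
\[
\bar\partial Y=YW,\qquad W=e^{-i\theta\sigma_3}\,\widehat\Phi^{-1}(\bar\partial\widehat\Phi)\,e^{i\theta\sigma_3},
\]
where $\bar\partial=\partial/\partial\bar\zeta$. We set $W=0$ for $|\zeta|\le K$. The matrix $W$ depends only on $t$, $T$ and the initial datum.

On the support of $W$ we have $1\le T|\lambda||\Im\lambda|\le2$. Therefore $|\Im\theta|=4|t\,\Re\lambda\,\Im\lambda|\le8$ there, and
\[
\|W(\zeta)\|\lesssim T|\lambda|^{3/2}\bigl(|m-m^0|(\zeta)+|m-m^0|(\bar\zeta)\bigr).
\]
Split the support into the pieces $\Sigma_N$ on which $N\le|\Re\lambda|\le2N$, where $N\ge K^2/4$ is dyadic. Each $\Sigma_N$ lies in four rectangles along the axes, of length $O(N^{1/2})$ and width $O(T^{-1}N^{-3/2})$. By \eqref{sup},
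\[
\sup_{z\in\C}\int_{\Sigma_N}\frac{\|W(\zeta)\|}{|z-\zeta|}\,dA(\zeta)\lesssim TN^{3/2-s}\log(TN).
\]
We sum over $N$ and use \eqref{K}. For large $C_2$ this gives
\begin{equation}\label{small}
\sup_{z\in\C}\frac1\pi\int\frac{\|W(\zeta)\|}{|z-\zeta|}\,dA(\zeta)\le\frac14 .
\end{equation}
Next, write $\lambda=\xi+i\eta$, so that $dA=d\xi\,d\eta/(4|\lambda|)$. Proposition \ref{prop:weyl}(3) and the Cauchy--Schwarz inequality give
\[
\int_{\Sigma_N}\|W\|\,dA\lesssim TN^{3/2}\cdot N^{-1}\cdot(TN)^{-1}\cdot N^{1/2}\cdot TN^{1-s}=TN^{1-s}.
\]
Since $\alpha<s-1$, it follows that
\begin{equation}\label{mom}
\int|\zeta|^p\,\|W\|\,dA\lesssim TK^{p+2-2s}\lesssim\Lambda^{p+1},\qquad0\le p\le2\alpha .
\end{equation}

\step{Step 2: Reduction to a holomorphic function.}
By \eqref{small}, the equation
\begin{equation}\label{S}
S(z)=\Id+\frac1\pi\int\frac{S(\zeta)W(\zeta)}{z-\zeta}\,dA(\zeta)
\end{equation}
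has a bounded solution with $\|S-\Id\|\le1/3$. It belongs to $W^{1,p}_{\rm loc}$ for every finite $p$, and $\bar\partial S=SW$. Consequently
\[
Z=YS^{-1}=\Psi^t\,\widehat\Phi\,e^{i\theta\sigma_3}S^{-1}
\]
satisfies $\bar\partial Z=0$, and so it is holomorphic in $|\zeta|>K$. Moreover,
\begin{equation}\label{compare}
\bigl|\log\|Z\|-\log\|\Psi^t\|\bigr|\le|\Im\theta|+\log4 .
\end{equation}
On every ray we have $\chi=1$ for large $|\zeta|$. Thus $Z$ is bounded on every ray by \eqref{flow}, and Lemma \ref{lem:PL} shows that $Z$ is bounded near infinity. So far this bound depends on the solution.

\step{Step 3: Quantitative bound for $Z$.}
We claim that
\begin{equation}\label{Z}
\|Z(\zeta)\|\lesssim1\qquad\text{for }|\zeta|\ge\Lambda .
\end{equation}
We work in the upper half-plane; the lower one is treated in the same way. Put
\[
f=\log\|\Psi^t\|,\qquad g=\log^+\bigl(\|Z\|/4\bigr).
\]
These functions are continuous, nonnegative and subharmonic, on $\C$ and on $|\zeta|>K$ respectively. Both vanish on the real axis, by the unitarity of $\Psi^t$ and by \eqref{compare}. Define
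\[
I_f(r)=\int_0^\pi f(re^{i\phi})\sin\phi\,d\phi,
\]
and define $I_g(r)$ in the same way.

In the half-disc of radius $4K$, the function $f$ lies below the harmonic function with the same boundary values. That function has the form $\sum_{n\ge1}\beta_n(r/4K)^n\sin n\phi$. Taking the first sine coefficient, we obtain
\[
I_f(2K)\le\tfrac12I_f(4K).
\]
Outside the half-disc of radius $2K$, the function $g$ is bounded, by Step 2. Hence
\begin{equation}\label{maj}
g(re^{i\phi})\le\sum_{n\ge1}\gamma_n(2K/r)^n\sin n\phi\qquad(r>2K),
\end{equation}
where the $\gamma_n$ are the sine coefficients of $g(2Ke^{i\phi})$. In particular,
\[
I_g(4K)\le\tfrac12I_g(2K).
\]
By \eqref{compare}, $|I_f-I_g|\le A$ at $r=2K$ and at $r=4K$, where $A\lesssim TK^4$. Combining these inequalities gives
\[
I_g(2K)\le\tfrac12I_f(4K)+A\le\tfrac14I_g(2K)+\tfrac32A,
\]
and therefore $I_g(2K)\le2A$. Since $g\ge0$ and $|\sin n\phi|\le n\sin\phi$, we have $|\gamma_n|\le nI_g(2K)$. Now \eqref{maj} yields $g(\zeta)\lesssim TK^5/|\zeta|$ for $|\zeta|\ge4K$. This proves \eqref{Z}.

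\step{Step 4: Conclusion.}
Let $z$ lie on the ray $\arg z=\pi/4$, with $|z|\ge2\Lambda$, and let $J=\lfloor2\alpha+1\rfloor$. For $\zeta$ in the support of $W$ we have $|z-\zeta|\gtrsim|z|+|\zeta|$. Hence
\[
\frac1{z-\zeta}=\sum_{n=1}^J\frac{\zeta^{n-1}}{z^n}+O\Bigl(\frac{|\zeta|^{2\alpha}}{|z|^{2\alpha+1}}\Bigr).
\]
We insert this into \eqref{S} and use \eqref{mom}. We also expand $Z$ in its Laurent series, whose $n$-th coefficient is $O(\Lambda^n)$ by \eqref{Z}. For $Y=ZS$ the result is
\[
Y(z)=\sum_{n=0}^JY_nz^{-n}+O\bigl((\Lambda/|z|)^{2\alpha+1}\bigr),\qquad\|Y_n\|\lesssim\Lambda^n .
\]
By \eqref{flow} and \eqref{ray}, $Y_0$ is diagonal and $\det Y_0=1$. Thus $|Y_{22}(z)|\gtrsim1$ for $|z|\ge C\Lambda$, and $Y_{12}/Y_{22}$ has an expansion of the same type.

With $\Psi$ as in \eqref{Psi}, set
\[
\psi(t,x)=\Psi(t,x,z)\,(m(0,z),1)^T,\qquad\widetilde m(x,z)=\psi_1(t,x)/\psi_2(t,x).
\]
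Then $\widetilde m(0,z)=Y_{12}/Y_{22}$. If Steps 1--3 are applied to the translate $u(\cdot,x+\cdot)$, the corresponding quotient is $\widetilde m(x,z)$. So the expansion holds for $\widetilde m(x,z)$, uniformly in $x$.

For very large $|z|$, the function $\widetilde m$ is the Weyl function of the smooth function $u(t)$. Therefore \eqref{ray} identifies the coefficients. Write $\alpha=j+\beta$ with $j$ an integer and $0<\beta<1$, and put $c_n=c_n[u(t)]$. For all $x\in\R$ and $|z|\ge C\Lambda$ we obtain
\begin{equation}\label{exp}
\widetilde m=\sum_{n=0}^jc_nz^{-2n-1}+O\bigl((\Lambda/|z|)^{2\alpha+1}\bigr),\qquad|c_n|\lesssim\Lambda^{2n+1}.
\end{equation}
By \eqref{equiv}, $\|\partial_x^nu(t)\|_{L^\infty}\lesssim\Lambda^{2n+1}$ for $n\le j$.

To estimate the H\"older seminorm, put
\[
R=z^{2j+1}\Bigl(\widetilde m-\sum_{n<j}c_nz^{-2n-1}\Bigr).
\]
The function $\widetilde m$ solves \eqref{ric} with potential $u(t)$. Using \eqref{exp} and the cancellations \eqref{rec}, we find
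\[
|R-c_j|\lesssim\Lambda^{2\alpha+1}|z|^{-2\beta},\qquad|R_x|\lesssim\Lambda^{2\alpha+1}|z|^{2-2\beta}.
\]
If $|x-y|\le(C\Lambda)^{-2}$, the choice $|z|^{-2}=|x-y|$ gives
\[
|c_j(x)-c_j(y)|\lesssim\Lambda^{2\alpha+1}|x-y|^\beta .
\]
For larger $|x-y|$, this follows from $|c_j|\lesssim\Lambda^{2j+1}$. The lower order part of $c_j$ satisfies the same estimate, because it is $O(\Lambda^{2j+1})$ and its derivative is $O(\Lambda^{2j+3})$. Hence $\|u(t)\|_{C^\alpha}\lesssim\Lambda^{2\alpha+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $1/2<\alpha<\min(1,s-1)$. Consider a family of solutions which is bounded in $L^\infty([-T,T];C^\alpha)$. Mollifying the equation in $x$ at scale $\epsilon$ gives
\[
|u(t,x)-u(t',x)|\lesssim\epsilon^\alpha+\epsilon^{\alpha-2}|t-t'|\qquad(0<\epsilon\le1).
\]
The family is therefore precompact for locally uniform convergence. Every limit is a solution and obeys the same bounds.

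By mollification and cutoff, choose $u_0^n\in C_c^\infty$ with $\|u_0^n\|_{C^s}\lesssim M$ and $u_0^n\to u_0$ locally uniformly. By Theorem \ref{thm:known} and Proposition \ref{prop:apriori}, a subsequence of the corresponding solutions converges to a global solution which satisfies (2). Uniqueness is Proposition \ref{prop:uniq}.

Suppose that (3) fails along a sequence of points $(t_n,x_n)$. Here $t_n$ is bounded, and in the first case $x_n$ is bounded too. Along a subsequence, $f_n(\cdot+x_n)$ and $g_n(\cdot+x_n)$ converge locally uniformly to the same $f\in C^s$. By compactness and uniqueness, both translated sequences of solutions converge locally uniformly to the solution with datum $f$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ap}]
By Theorem \ref{thm:main}(3), the translates $u(t,\cdot+x_n)$ converge uniformly whenever $u_0(\cdot+x_n)$ does. This gives the first assertion, by Bochner's criterion and the module containment theorem \cite{Fink}. For the second, let $U(t,y)$ be the value at $(t,0)$ of the solution with datum $x\mapsto U_0(y+\omega x)$. It is continuous by Theorem \ref{thm:main}(3), and $u(t,x)=U(t,\omega x)$ by translation invariance.
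\end{proof}

\section{Growth of the amplitude}\label{sect:growth}

The upper bound in Theorem \ref{thm:growth} follows from Theorem \ref{thm:main}(2), since $\kappa\to1$ as $s\to\infty$. For the lower bound we let $N$ traveling waves collide at one point. The following description of multi-solitons is classical \cite{KN,Steudel}; we verify it in Appendix \ref{app:sol}.

\begin{lemma}\label{lem:sol}
Let $\lambda_1,\dots,\lambda_N$ be distinct points of the upper half-plane. Let $\zeta_j$ be their square roots in the first quadrant, and put $E_j=e^{-2i(\lambda_jx+2\lambda_j^2t)}$. For each $(t,x)$ there are unique polynomials $a(\lambda)$ and $b(\lambda)$, with $\deg a\le N$, $\deg b\le N-1$ and $a(0)=1$, such that
\begin{equation}\label{interp}
\zeta_jb(\lambda_j)=-E_ja(\lambda_j),\qquad a(\bar\lambda_j)=\bar\zeta_j\bar E_jb(\bar\lambda_j),\qquad1\le j\le N .
\end{equation}
The polynomial $a$ has degree exactly $N$. Put $m=\zeta b/a^\sharp$ and $u=2i\lim_{\zeta\to\infty}\zeta m$. Then $u$ is a smooth solution of DNLS whose $x$-derivatives of every order are bounded on $\R^2$. Moreover, $m=\sum_nc_n[u]\zeta^{-2n-1}$ for large $|\zeta|$.
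\end{lemma}

Let $N$ be large, and let $u_N$ be this solution with
\[
\lambda_j=\frac jN+i,\qquad1\le j\le N .
\]
Below, implicit constants are independent of $N$ and $x$.

\step{Step 1: The amplitude at the collision.}
At $(t,x)=(0,0)$ we have $E_j=1$. By \eqref{interp}, the polynomial $a(\zeta^2)+\zeta b(\zeta^2)$, of degree $2N$, vanishes at the $2N$ points $\zeta_j$ and $-\bar\zeta_j$. The quotient of its two highest coefficients is determined by the sum of these roots. Hence
\begin{equation}\label{peak}
|u_N(0,0)|=4\sum_{j=1}^N\Im\zeta_j\ge N .
\end{equation}
Amplitude formulas of this kind are known; see \cite{Wright}.

\step{Step 2: Uniform bounds at time $t_N=2N\log N$.}
We claim that, for every $n\ge0$,
\begin{equation}\label{calm}
\|\partial_x^nu_N(t_N)\|_{L^\infty}\le C_n,\qquad\text{with $C_n$ independent of $N$}.
\end{equation}
Fix $x$ and take $t=t_N$. For $j\ne k$ put
\[
w_{|j-k|}=\log\Bigl|\frac{\lambda_j-\bar\lambda_k}{\lambda_j-\lambda_k}\Bigr|\in(0,3\log N],
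\]
and define
\[
s_j=\log|E_j|+\sum_{k<j}w_{j-k}-\sum_{k>j}w_{k-j}.
\]
Since $\log|E_j|=2x+8t_Nj/N$, we have
\begin{equation}\label{gap}
s_{j+1}-s_j=16\log N+w_j+w_{N-j}\ge16\log N .
\end{equation}
Choose $j_*\in\{0,\dots,N\}$ so that $s_j\le0$ exactly when $j\le j_*$. Put
\[
p_j=\begin{cases}\bar\lambda_j,&j\le j_*,\\ \lambda_j,&j>j_*,\end{cases}\qquad
q(\lambda)=\prod_{j}(\lambda-p_j),\qquad d_j=\frac{q^\sharp(p_j)}{q'(p_j)} .
\]
Let $a_N$ be the leading coefficient of $a$. By partial fractions, $a=a_Nq\mathcal A$ and $b=a_Nq^\sharp\mathcal B$, where
\[
\mathcal A=1+\sum_j\frac{A_j}{\lambda-p_j},\qquad\mathcal B=\sum_j\frac{B_j}{\lambda-\bar p_j}.
\]
The conditions \eqref{interp} become
\begin{equation}\label{sys}
A_j=\epsilon_j\mathcal B(p_j),\qquad B_j=\epsilon_j'\mathcal A(\bar p_j),
\end{equation}
with
\[
(\epsilon_j,\epsilon_j')=\begin{cases}\bigl(\bar\zeta_j\bar E_jd_j,\ -E_j\bar d_j/\zeta_j\bigr),&j\le j_*,\\[2pt]
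\bigl(-\zeta_jd_j/E_j,\ \bar d_j/(\bar\zeta_j\bar E_j)\bigr),&j>j_* .\end{cases}
\]
In both cases $\Re(\epsilon_j\epsilon_j')\le0$, because $\Re\lambda_j>0$.

From the definition of $d_j$,
\[
\begin{aligned}
\log|E_jd_j/2|&=s_j+2\sum_{j<k\le j_*}w_{k-j}&&(j\le j_*),\\
\log|d_j/(2E_j)|&=-s_j+2\sum_{j_*<k<j}w_{j-k}&&(j>j_*).
\end{aligned}
\]
By \eqref{gap}, both expressions are nonpositive, and they are at most $-10\log N$ for $j\notin\{j_*,j_*+1\}$. At most one of the two remaining indices has $|s_j|<8\log N$. Thus there is an index $j_0$ such that
\[
|\epsilon_{j_0}|+|\epsilon_{j_0}'|\lesssim1,\qquad|\epsilon_j|+|\epsilon_j'|\lesssim N^{-8}\quad(j\ne j_0).
\]

Let $X=1+\sum_j(|A_j|+|B_j|)$. Since $|p_j-\bar p_k|\ge1/N$ for all $j$ and $k$, the system \eqref{sys} gives $|A_j|+|B_j|\lesssim N^{-7}X$ for $j\ne j_0$. For $j=j_0$ it reads
\[
A_j-\frac{\epsilon_jB_j}{p_j-\bar p_j}=O(N^{-5}X),\qquad
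B_j+\frac{\epsilon_j'A_j}{p_j-\bar p_j}=\epsilon_j'+O(N^{-5}X).
\]
The determinant of this pair of equations is $1-\epsilon_j\epsilon_j'/4$, which has modulus at least $1$. Hence $X\lesssim1+N^{-5}X$, and $X\lesssim1$ for large $N$.

It follows that $\zeta m=(a_N/\bar a_N)\,\lambda\mathcal B/\mathcal A^\sharp$ is holomorphic and uniformly bounded on $|\lambda|\ge C$, with $C$ independent of $N$ and $x$. Cauchy's estimates and \eqref{equiv} now give \eqref{calm}.

\step{Step 3: Conclusion.}
Put $v_N(x)=\overline{u_N(t_N,-x)}$. The solution with datum $v_N$ is $\overline{u_N(t_N-t,-x)}$. By \eqref{peak}, its modulus at $(t_N,0)$ is at least $N$.

Fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. Consider sums over large $N$,
\[
u_0(x)=\sum_N\chi\Bigl(\frac{x-y_N}{R_N}\Bigr)v_N(x-y_N),
\]
with $R_N\ge1$ and with supports at mutual distance at least $1$. By \eqref{calm}, every such sum belongs to $C_b^\infty$. It also satisfies $\|u_0\|_{C^{5/2}}\le M$, with $M$ independent of the choice of $R_N$ and $y_N$.

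By Theorem \ref{thm:main}(3), we can choose $R_N$ with the following property. If $\|f\|_{C^{5/2}}\le M$ and $f=v_N$ on $[-R_N,R_N]$, then the solution with datum $f$ has modulus at least $N-1$ at $(t_N,0)$. We then choose the centers $y_N$ so that the supports are separated. The solution with datum $u_0$ satisfies
\[
|u(t_N,y_N)|\ge N-1,\qquad t_N=2N\log N .
\]
This proves Theorem \ref{thm:growth}. \qed

\appendix

\section{The transfer matrix of an admissible solution}\label{app:flow}

We prove Lemma \ref{lem:flow}. We may assume that $u$ is bounded in $C^\alpha$ on $I$, with $1/2<\alpha<1$.

\step{Step 1: Regularization.}
Let $u_\epsilon=u*\varrho_\epsilon$ be a standard mollification in $x$, and let $\mathcal N(z)=|z|^2z$. The error made by $u_\epsilon$ in the equation is
\[
r_\epsilon=\partial_x\bigl(\mathcal N(u_\epsilon)-\mathcal N(u)*\varrho_\epsilon\bigr).
\]
As in \cite{CET}, we write $z=u_\epsilon(t,x)$ and use $\int\varrho_\epsilon'=0$ to get
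\[
r_\epsilon(t,x)=-\int\varrho_\epsilon'(x-y)\bigl[\mathcal N(u(t,y))-\mathcal N(z)-d\mathcal N(z)(u(t,y)-z)\bigr]dy=O(\epsilon^{2\alpha-1}).
\]
Let $L_\epsilon$ and $P_\epsilon$ be given by \eqref{lax} with potential $u_\epsilon$. Starting from $\Psi_\epsilon(0,0,\zeta)=\Id$, solve $\partial_t\Psi_\epsilon=P_\epsilon\Psi_\epsilon$ along $x=0$, and then solve $\partial_x\Psi_\epsilon=L_\epsilon\Psi_\epsilon$ for each $t$. The defect $\partial_t\Psi_\epsilon-P_\epsilon\Psi_\epsilon$ vanishes at $x=0$. By \eqref{curv}, it solves the $x$-equation with a source term $O(|\zeta|\epsilon^{2\alpha-1})\Psi_\epsilon$. Therefore
\begin{equation}\label{defect}
\partial_t\Psi_\epsilon=(P_\epsilon+o(1))\Psi_\epsilon\qquad\text{as }\epsilon\to0,
\end{equation}
uniformly for $t\in I$ and locally uniformly in $(x,\zeta)$.

\step{Step 2: Uniform bounds.}
Fix $x_0$ and let $\delta=c(1+|\zeta|)^{-2}$, with $c$ small. Let $\phi\ge0$ be a bump function supported in $|x-x_0|\le\delta$, with $\int\phi=1$ and $\int|\phi'|\lesssim1/\delta$. Put $A(t)=\int\phi\Psi_\epsilon\,dx$. By the $x$-equation, $\Psi_\epsilon(t,x)=G(t,x)A(t)$ for $|x-x_0|\le\delta$, with $\|G^{\pm1}\|\le2$.

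The only term of $P_\epsilon$ which is not uniformly bounded contains $\partial_xQ_\epsilon$, and
\[
\int\phi\,\partial_xQ_\epsilon\,\Psi_\epsilon\,dx=-\int Q_\epsilon(\phi'+\phi L_\epsilon)\Psi_\epsilon\,dx .
\]
Thus \eqref{defect} gives $A'=HA$ with $\|H(t)\|\le C(1+|\zeta|)^4+o(1)$. For every vector $v$ we obtain
\begin{equation}\label{gron}
|\Psi_\epsilon(t,x_0)v|\le4\exp\bigl(C(1+|\zeta|)^4+o(1)\bigr)\,|\Psi_\epsilon(0,x_0)v|,
\end{equation}
where $C$ is independent of $x_0$ and $\zeta$.

If $\delta$ is taken smaller, then $A$ is Lipschitz uniformly in $\epsilon$, and $\Psi_\epsilon(t,x_0)-A(t)=O(\delta)$, locally uniformly in $(x_0,\zeta)$. Hence $\Psi_\epsilon$ is equicontinuous in $t$. It is also equicontinuous in $x$ and holomorphic in $\zeta$. A subsequence therefore converges locally uniformly to a matrix $\Psi$ with $\Psi_x=L\Psi$. For smooth $u$, this is the solution of \eqref{Psi}. We set $\Psi^t=\Psi(t,0,\cdot)$. Assertion (1) follows from \eqref{gron} and the symmetries of $P_\epsilon$.

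\step{Step 3: Evolution of the Weyl solutions.}
Fix a ray and let $|\zeta|$ be large. Let $m(t,x)$ be the Weyl function of $u(t)$. By \eqref{gron}, a solution $\Psi v$ which tends to zero at one spatial end when $t=0$ does so for every $t\in I$. By Proposition \ref{prop:weyl}(1), the identity \eqref{flow} holds with a diagonal matrix $D$. Moreover $\det D\to1$ along the ray. It remains to show that $|D_{22}|$ is bounded above and below. Here
\[
D_{22}=\psi_2(t,0)e^{-2i\lambda^2t},\qquad\psi=\Psi\,(m(0,0),1)^T,
\]
and $\psi_2$ never vanishes.

By \eqref{ray} and \eqref{ric},
\[
2i\zeta m=u+O(|\lambda|^{-\alpha}),\qquad\zeta m_x=O(|\lambda|^{1-\alpha}).
\]
We use the second bound at distances below $1/|\lambda|$ and the first at larger distances. This gives $\|\zeta m\|_{C^\alpha}\lesssim1$, uniformly along the ray.

Fix an even $\phi\in C_c^\infty((-1,1))$ with $\int\phi=1$, and put $\ell(t)=\int\phi\log|\psi_2(t,x)|\,dx$. We differentiate the regularized version of $\ell$ using \eqref{defect}, and integrate the term containing $\partial_x\bar u_\epsilon$ by parts. We may then let $\epsilon\to0$, since the regularized quotients $\psi_1/\psi_2$ converge in $C^1_x$ by \eqref{ric}. The result is $\ell(t)-\ell(0)=\Re\int_0^t\mathcal F\,dt'$, where
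\[
\mathcal F=\int\phi\bigl(2i\lambda^2-i\lambda|u|^2-2\zeta^3\bar um+\zeta|u|^2\bar um\bigr)dx-i\zeta\int\bar u\,(\phi m)_x\,dx .
\]
Multiplying \eqref{ric} by $i\zeta\bar u$ gives
\[
-i\lambda|u|^2-2\zeta^3\bar um=i\lambda\bar u^2m^2-i\zeta\bar um_x .
\]
Therefore
\[
\mathcal F=2i\lambda^2-2i\int\phi\bar u\,(\zeta m)_x\,dx+O(1).
\]
Young's inequality \cite{Young} states that $|\int fg'|\lesssim\|f\|_{C^\alpha}\|g\|_{C^\alpha}$ when $\alpha>1/2$ and $f$ is supported in $[-1,1]$. Hence $\mathcal F=2i\lambda^2+O(1)$.

Finally, $\partial_x\log|\psi_2|=\Re(i\lambda)+O(1)$. Since $\phi$ is even, $\ell(t)=\log|\psi_2(t,0)|+O(1)$. Thus $\log|D_{22}|=O(1)$, which proves (2). \qed

\section{The multi-soliton solutions}\label{app:sol}

We prove Lemma \ref{lem:sol} by the usual dressing argument. The system \eqref{interp} consists of $2N$ homogeneous linear equations in $2N+1$ unknowns, so it has a nonzero solution. For any nonzero solution, the polynomial
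\[
\Delta=aa^\sharp+\lambda bb^\sharp
\]
has degree at most $2N$ and vanishes at every $\lambda_j$ and $\bar\lambda_j$. It equals $|a|^2+\lambda|b|^2$ for $\lambda>0$, so it is not identically zero. Hence $\Delta$ is a positive multiple of $\prod_j(\lambda-\lambda_j)(\lambda-\bar\lambda_j)$. It follows that $a(0)\ne0$ and $\deg a=N$.

The solution with $a(0)=1$ is therefore unique, and it is smooth in $(t,x)$. For this solution $\Delta$ is independent of $(t,x)$. Consequently the coefficients of $a$ and $b$ are bounded on $\R^2$, and $|a_N|$ is a nonzero constant. The Laurent coefficients of $m$ at infinity are thus bounded on $\R^2$.

Put
\[
V=\begin{pmatrix}a&\zeta b\\-\zeta b^\sharp&a^\sharp\end{pmatrix},\qquad\Psi=Ve^{-i(\lambda x+2\lambda^2t)\sigma_3}.
\]
The determinant $\Delta$ of $\Psi$ has simple zeros at $\pm\zeta_j$ and $\pm\bar\zeta_j$. By \eqref{interp}, the kernel of $\Psi$ at each of these points is spanned by $(1,1)^T$ or $(1,-1)^T$, independently of $(t,x)$. Hence the rational functions $\Psi_x\Psi^{-1}$ and $\Psi_t\Psi^{-1}$ have no finite poles. They are polynomials in $\zeta$, and they vanish at $\zeta=0$, where $V=\Id$.

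The matrices $V_xV^{-1}$ and $V_tV^{-1}$ are bounded at infinity. So $\Psi_x\Psi^{-1}$ and $\Psi_t\Psi^{-1}$ consist of the positive powers of $\zeta$ in $-i\lambda\Gamma$ and $-2i\lambda^2\Gamma$ respectively, where
\[
\Gamma=V\sigma_3V^{-1}=\frac1{1+mm^\sharp}\begin{pmatrix}1-mm^\sharp&-2m\\-2m^\sharp&mm^\sharp-1\end{pmatrix}.
\]
Since $m=u/(2i\zeta)+O(\zeta^{-3})$, this gives $\Psi_x\Psi^{-1}=L$. Thus $m$ solves \eqref{ric}, and its Laurent coefficients are the $c_n[u]$. By \eqref{equiv}, all $x$-derivatives of $u$ are bounded. Inserting
\[
c_0=\frac u{2i},\qquad c_1=\frac{u_x}4-\frac{|u|^2u}{8i}
\]
into $-2i\lambda^2\Gamma$ gives $\Psi_t\Psi^{-1}=P$. By \eqref{curv}, $u$ solves DNLS. \qed

\end{document}
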